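# Wrapped Fukaya categories of arbitrary real hyperplane arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, over $\mathbb Z$, the wrapped Fukaya category of the complexified complement of every real hyperplane arrangement. Earlier general results required the arrangement to be simple. The answer is an explicit localization of the derived category of a finite-rank algebra whose graded Cartan matrix is the Varchenko matrix. In particular, it depends only on the oriented matroid. The wrapped Floer cohomology of the chambers has a basis indexed by lattice points of positive Bergman fans. The results apply to $M_{0,N}$ and, over $\mathbb F_2$, to discriminant complements of finite Coxeter groups, where the algebra is the nilCoxeter algebra. For simple arrangements we recover the hypertoric algebras $\tilde B(\mathcal V)$.

## 1. Introduction

### 1.1. Known results

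Lauda, Licata and Manion [LLM1] proposed an algebraic description of the Fukaya category of a complexified hyperplane complement. For a simple polarized arrangement $\mathcal V$, they conjectured that a partially wrapped category is governed by the hypertoric convolution algebra $\tilde B(\mathcal V)$. They proved this for cyclic arrangements, where $\tilde B(\mathcal V)$ is an Ozsváth–Szabó algebra, and developed the homological theory of these algebras in [LLM2].

Punctured spheres had been treated in [AAEKO], and generic arrangements by Lekili and Polishchuk [LP]. The strongest result I know is that of Lee, Li, Liu and Mak [LLLM], who proved the conjecture for all simple polarized arrangements.

Here *simple* means that any $k$ hyperplanes with a common point meet in codimension $k$. This excludes the irreducible reflection arrangements of rank at least two, and the arrangements defining $M_{0,N}$ for $N\ge5$. This paper treats all real arrangements.

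### 1.2. Results

Let $\ell_1,\dots,\ell_n$ be pairwise non-proportional linear forms spanning $(\mathbb R^d)^*$. Put
$$M=\{z\in\mathbb C^d:\ \ell_i(z)\ne0\text{ for all }i\},\qquad Q(z)=z_1^2+\dots+z_d^2 .$$
Write $\mathcal W(M)$ for the wrapped Fukaya category, and $\mathcal W(M,Q)$ for the category stopped at the fibre $Q^{-1}(-\infty)$. Both are defined over $\mathbb Z$ and graded using $dz_1\wedge\dots\wedge dz_d$. Each real chamber $C$ defines an object $L_C$ of both.

Identify chambers with their sign vectors. Let $\operatorname{sep}(C,D)\in\{0,1\}^n$ indicate the hyperplanes separating $C$ from $D$. Say that $D$ is *between* $C$ and $E$ if $\operatorname{sep}(C,D)+\operatorname{sep}(D,E)=\operatorname{sep}(C,E)$.

Let $\mathsf V$ be the ring with $\mathbb Z$-basis $v_{CD}$, indexed by pairs of chambers, whose only nonzero products of basis elements are
$$v_{CD}\,v_{DE}=v_{CE}\qquad\text{for $D$ between $C$ and $E$.}$$
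It lies in cohomological degree $0$. Give $v_{CD}$ the *weight* $\operatorname{sep}(C,D)$. The weighted Cartan matrix is then Varchenko's matrix [V].

Let $D^b(\mathsf V)$ be the bounded dg derived category of finitely generated right modules. Let $S_C$ be the rank-one module at $C$, placed in weight $0$. The shift $\langle w\rangle$ raises weights by $w$, and $\mathbf 1=(1,\dots,1)$.

**Theorem A.** *There is a quasi-equivalence*
$$\operatorname{Tw}\mathcal W(M,Q)\simeq D^b(\mathsf V),\qquad L_C\mapsto S_C .$$
*Thus the chambers generate. Their endomorphism $A_\infty$-algebra is quasi-isomorphic to the path algebra on arrows $a_{CD}$ $(C\ne D)$ of degree $1$, with differential*
$$da_{CE}=\sum_{D\text{ strictly between }C\text{ and }E}a_{CD}\,a_{DE}.\tag{1}$$

We will see that $\operatorname{Ext}^*(S_C,S_{-C}\langle\mathbf 1\rangle)$ is $\mathbb Z$, in degree $d$. Let $\Delta_C$ be a generator.

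For a face $\sigma$ of $C$, including $0$ and $C$ itself, put $I(\sigma)=\{i:\ell_i|_\sigma=0\}$. Define
$$\operatorname{Berg}(C)=\{w\in\mathbb Z^n:\ \text{each set }\{i:w_i\ge j\},\ j\in\mathbb Z,\text{ is }I(\sigma)\text{ for a face $\sigma$ of $C$}\}.$$
These are the lattice points of the positive Bergman fan of $C$ [AKW]. Let $\rho(w)$ be the maximum of $\sum_{i\in b}w_i$ over all bases $\{\ell_i\}_{i\in b}$.

**Theorem B.**

1. *There is a quasi-equivalence $\operatorname{Tw}\mathcal W(M)\simeq D^b(\mathsf V)/\langle\operatorname{Cone}\Delta_C\rangle_C$, and*
$$HW^*(L_C,L_D)\cong\bigoplus_{w\in\operatorname{Berg}(C),\ (-1)^wC=D}\mathbb Z[-\rho(w)].\tag{2}$$
2. *Let $U=M\cap\{\ell_n=1\}$, and grade $\mathsf V$ by the last coordinate of the weight. Then*
$$\operatorname{Tw}\mathcal W(U)\simeq D^b(\operatorname{gr}\mathsf V)/\langle(\operatorname{Cone}\Delta_C)\langle m\rangle\rangle_{C,m}.$$
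*The chambers of $U$ generate, and their wrapped Floer cohomology is the part of (2) with $w_n=0$.*

Every real affine arrangement with a vertex arises in part 2. If there is no vertex, the complement has a factor $\mathbb C$ and its wrapped category vanishes. So **the wrapped Fukaya category of any complexified real arrangement complement is determined, explicitly, by the sign vectors of the chambers.** This is a symplectic counterpart of Salvetti's description of the homotopy type [S]. For the reflection arrangement of type $A_{N-2}$, part 2 computes $\mathcal W(M_{0,N})$.

The next theorem shows what replaces $\tilde B(\mathcal V)$. Let $\Pi$ be the path category with objects $\alpha\in\{\pm\}^n$, arrows $s_i$ of degree $1$ changing the $i$th sign, and relations $s_is_j=s_js_i$. Ungraded, it is the category of character line bundles on $[\mathbb A^n/\mu_2^n]$.

**Theorem C.** *The category $\operatorname{Tw}\mathcal W(M,Q)$ is the dg quotient of $\operatorname{Tw}\Pi$ by the sign vectors that are not chambers. If $U$ is the complement of a simple polarized arrangement $\mathcal V$, then the $w_n=0$ part of the endomorphism algebra of the bounded feasible chambers is formal, with cohomology $\tilde B(\mathcal V)$.*

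**Theorem D.** *Let $W$ be a finite reflection group on $\mathbb R^d$ with no nonzero fixed vector, and let $M$ be the complement of its reflection arrangement. Let $\mathcal N_W$ be its nilCoxeter algebra. Over $\mathbb F_2$,*
$$\operatorname{Tw}\mathcal W(M/W,Q)\simeq D^b(\mathcal N_W),\qquad \operatorname{Tw}\mathcal W(M/W)\simeq D^b(\mathcal N_W)/\langle\operatorname{Cone}\Delta\rangle ,$$
*where $\Delta\in\operatorname{Ext}^d_{\mathcal N_W}(\mathbb F_2,\mathbb F_2)$ is induced by the classes $\Delta_C$.*

For a symmetric group, $M/W$ is the space of centred unordered configurations in the plane.

I do not treat the stop of a linear potential, which is the one used in [LLLM]. The proofs here do not use that paper.

### 1.3. Method and credit

The chambers are dual to *tubes*, which are small rotations of the affine Lagrangians $p+i\mathbb R^d$ with $p\in C$. The Floer theory of the tubes is a linear problem, and it gives $\mathsf V$. Koszul duality then gives the whole category, once we know that the chambers generate and that their chords wind around the hyperplanes in one direction. Both facts come from the action of $GL_2(\mathbb R)$ on $\mathbb C^d=\mathbb R^d\otimes\mathbb R^2$. This action preserves every complexified real hyperplane, so we never need to resolve the arrangement.

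Several ideas have precedents.

- Imaginary tubes over faces are central to Kapranov and Schechtman's description of perverse sheaves [KS].
- Computing with parallel Lagrangians follows Auroux's treatment of strands algebras [Au].
- Koszul duality in wrapped Floer theory is studied in [EL].
- Obtaining a wrapped category by inverting a rotation is an idea of Abouzaid and Seidel.

The algebra (1) is the magnitude cochain algebra of the chamber graph; see [AI] for the relation with Ext. Its cohomology groups are known from the work of Koizumi [K], following Koizumi–Liu [KL], and the mod 2 ring is studied in [L]. Section 3 gives a short derivation in the form we need. Theorem A identifies this magnitude cohomology with partially wrapped Floer cohomology.

## 2. Tools from wrapped Floer theory

We use the framework of Ganatra, Pardon and Shende. Let $X$ be a Liouville manifold with Liouville field $Z$. We regard $\partial_\infty X$ as the space of $Z$-trajectories outside the core. A *stop* is any closed subset $\mathfrak s\subset\partial_\infty X$. Its *relative core* is the union of the core and the trajectories in $\mathfrak s$. The first two facts below are from [GPS1, §3] and [GPS2, §2].

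**(F1)** We have $HW_{\mathfrak s}(K,L)=\varinjlim HF(K^+,L)$, over the filtered category of positive isotopies $K\rightsquigarrow K^+$ avoiding $\mathfrak s$. Transition maps are products with continuation elements, which are invertible in $\mathcal W(X,\mathfrak s)$. A transition map is an isomorphism if the isotopy never meets $\partial_\infty L$. Exact isotopies avoiding $\mathfrak s$ induce isomorphisms of objects. By compactness, $HW_{\bigcap\mathfrak s_R}=\varinjlim HW_{\mathfrak s_R}$ for a decreasing family of stops.

**(F2)** A positive isotopy $K_t$, $t\ge0$, is cofinal if its boundary follows a complete Reeb flow on $\partial_\infty X\setminus\mathfrak s$. It is also cofinal if its boundary eventually stays in any given neighbourhood of $\mathfrak s$.

**(F3)** [GPS2, Theorem 1.5] The cylindrized product $K\mathbin{\tilde\times}L$ defines a fully faithful Künneth functor for stopped Liouville manifolds. The relative core of the product is the product of the relative cores.

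**(F4)** [GPS2, Theorem 1.10] Suppose an isotopy crosses $\mathfrak s$ once, transversely, at a point near which $\mathfrak s$ is a smooth Legendrian. Then its two ends and the linking disc at that point form an exact triangle.

**Weights.** Fix a principal covering of $X$ with abelian structure group. A *weighted* object is an object $K$ with a section $\vartheta^K$ of the covering over $K$. A generator $q$ of $CF(K,L)$ has weight $\vartheta^K(q)-\vartheta^L(q)$. Discs are simply connected, so all the operations and morphisms above preserve weights.

Let $K\langle w\rangle$ be $K$ with the section $\vartheta^K-w$. Between weighted objects, $\operatorname{Hom}^*$ means morphisms of weight zero. The next two lemmas hold with or without weights.

**Lemma 2.1.** *Let $g_t$ be a contact flow that takes a compact set $B\subset\partial_\infty X$ into itself for $t\ge0$. Then $\mathcal W(X,B)\to\mathcal W(X,\bigcap_tg_tB)$ is a quasi-equivalence.*

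*Proof.* Lift $g_t$ to a Hamiltonian flow. If $K$ avoids $B$, then $g_sK$ avoids $g_tB$ for $0\le s\le t$. By isotopy invariance, $\mathcal W(X,B)\to\mathcal W(X,g_tB)$ is isomorphic on cohomology to the equivalence induced by $g_t$. Now pass to the limit using (F1). ∎

**Lemma 2.2.** *Let $\mathfrak c$ be the relative core of $(X,\mathfrak s)$. Let $\mathfrak d_j\subset\mathfrak c$ be relatively open subsets that are connected smooth Lagrangians. Suppose the object $L_j$ meets $\mathfrak c$ exactly once, transversely, in $\mathfrak d_j$. Then every object $K$ with $K\cap\mathfrak c\subset\bigcup_j\mathfrak d_j$ is a twisted complex on the $L_j$.*

*Proof.* This is the argument for [GPS2, Theorems 1.13–1.14], which needs smoothness of $\mathfrak c$ only where $\mathfrak c$ meets $K$.

Take the product with $(\mathbb C,\{\pm\infty\})$. Let $\gamma_s$ be an isotopy of $i\mathbb R$ moving one end through $+\infty$. The final curve is a zero object, hence so is its product with $K$.

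In the chart $X\times S^1$ at infinity, the stop is $\mathfrak c\times\{\pm\infty\}$. Each end of $\gamma_s$ contributes a Legendrian lift of $K$ to the boundary of $K\mathbin{\tilde\times}\gamma_s$. The rest of that boundary lies over a small neighbourhood of $\partial_\infty K$ and misses the stop. So the isotopy meets the stop only in $(K\cap\mathfrak c)\times\{+\infty\}$, where the stop is a smooth Legendrian.

After a small perturbation there are finitely many crossings, all transverse. By (F4), $K\mathbin{\tilde\times}i\mathbb R$ is a twisted complex on the linking discs of the $\mathfrak d_j\times\{+\infty\}$. For $K=L_j$ there is exactly one crossing, so the $j$th linking disc is a shift of $L_j\mathbin{\tilde\times}i\mathbb R$. Apply (F3). ∎

## 3. Extensions over $\mathsf V$

Faces are relatively open. For a face $\sigma$ of $C$, let $1_\sigma$ be the indicator vector of $I(\sigma)$. Let $C^\sigma$ be the chamber obtained from $C$ by reversing the signs in $I(\sigma)$.

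The projective module $P_C=v_{CC}\mathsf V$ has basis $\{v_{CD}\}_D$. Define:

- the submodule $J_\sigma$, spanned by the $v_{CD}$ with $\operatorname{sep}(C,D)\ge1_\sigma$;
- the quotient $P_C^\sigma$, with basis the $v_{CD}$ for which $\operatorname{sep}(C,D)$ vanishes on $I(\sigma)$.

Thus $P_C^0=S_C$. Left multiplication by $v_{CC^\sigma}$ gives
$$J_\sigma\cong P^\sigma_{C^\sigma}\langle1_\sigma\rangle .\tag{3}$$

**Lemma 3.1.** *The inclusions, with the incidence signs of the faces $\tau$ of $C$, give an exact sequence*
$$0\to J_\sigma\to\cdots\to\bigoplus_{\tau\ge\sigma,\ \operatorname{codim}\tau=2}J_\tau\to\bigoplus_{\tau\ge\sigma,\ \operatorname{codim}\tau=1}J_\tau\to P_C\to P_C^\sigma\to0 .$$

*Proof.* Consider the component at a chamber $D$. It depends only on the hyperplanes in $I(\sigma)$. So we may divide by the span of $\sigma$ and assume $\sigma=0$. For $D=C$ the sequence is $\mathbb Z\xrightarrow{\sim}\mathbb Z$.

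For $D\ne C$, choose $p\in D$. The union of the faces $\tau$ with $1_\tau\le\operatorname{sep}(C,D)$ is
$$\Omega=\{q\in\bar C:\ q-tp\in C\text{ for all small }t>0\}.$$
Our complex is the cellular complex computing $H_c^*(\Omega)$. Since $p\notin\bar C$, each line parallel to $p$ meets $\Omega$ in the empty set or in a half-open interval $[t_0,t_1)$, where $t_1\le\infty$. These sets have zero compactly supported cohomology. Projecting along $p$ gives $H_c^*(\Omega)=0$. ∎

For $\sigma=0$, this sequence defines $\Delta_C\in\operatorname{Ext}^d(S_C,S_{-C}\langle\mathbf 1\rangle)$.

**Proposition 3.2** (compare [K]). *The group $\operatorname{Ext}^*(S_C,S_D\langle w\rangle)$ is $\mathbb Z[-\rho(w)]$ if $w\ge0$, $w\in\operatorname{Berg}(C)$ and $D=(-1)^wC$. Otherwise it is zero. For $w\ge0$, composition with $\Delta_C$ is an isomorphism*
$$\operatorname{Ext}^*(S_{-C},S_D\langle w\rangle)\to\operatorname{Ext}^{*+d}(S_C,S_D\langle w+\mathbf 1\rangle).$$

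*Proof.* For $w\ge0$, the greedy algorithm gives $\rho(w)=\sum_{j\ge1}\operatorname{rank}\{\ell_i:w_i\ge j\}$.

We prove the same description for $\operatorname{Ext}^*(P_C^\sigma,S_D\langle w\rangle)$, with the additional condition $\operatorname{supp}w\subset I(\sigma)$. The module $P_C^\sigma$ has a projective resolution starting with $P_C$ whose later terms have nonnegative, nonzero weights. This settles the cases $w\not\ge0$ and $w=0$.

Otherwise, induct on $|w|=\sum w_i$ and apply Lemma 3.1. The term $P_C$ contributes nothing. By (3) and induction, $J_\tau$ contributes only if $w-1_\tau$ is nonnegative and supported in $I(\tau)$. This forces $I(\tau)=\operatorname{supp}w$, so at most one term contributes. Its contribution is
$$\operatorname{Ext}^{*-\operatorname{codim}\tau}\bigl(P^\tau_{C^\tau},S_D\langle w-1_\tau\rangle\bigr).$$
Modulo the span of $\tau$, the cones $C$ and $C^\tau$ are opposite. Hence their faces above $\tau$ have the same sets $I(\cdot)$, and the induction is complete.

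If $\sigma=0$ and $w\ge\mathbf 1$, only the leftmost term of the sequence contributes. This is the last assertion. ∎

## 4. The geometry at infinity

### 4.1. The Liouville manifold

Normalize $|\ell_i|=1$. Write $z=x+iy$, $f=\prod\ell_i$ and $u=\nabla\log|f|$. For the real inner product on $\mathbb C^d$,
$$\langle u(z),v\rangle=\sum_i\operatorname{Re}\frac{\ell_i(v)}{\ell_i(z)} .$$

**Lemma 4.1.**

(a) *We have $\langle u,z\rangle=n$ and $\langle u,iz\rangle=0$. For any real-linear map $A:\mathbb C\to\mathbb C$, applied to each coordinate, $|\langle u,Az\rangle|\le n\|A\|$.*

(b) *There is $\kappa>0$ such that $|u(z)|\ge\kappa/\min_i|\ell_i(z)|$.*

*Proof.* Part (a) holds because the $\ell_i$ are real, so that $\ell_i(Az)=A\ell_i(z)$.

Suppose (b) fails. By homogeneity there are $z_k$ with $\min_i|\ell_i(z_k)|=1$ and $u(z_k)\to0$. Passing to a subsequence, $\ell_i(z_k)$ converges for $i$ in a nonempty set $I$ and tends to infinity for $i\notin I$. Images of linear maps are closed, so some $v$ satisfies $\ell_i(v)=\lim\ell_i(z_k)$ for all $i\in I$. Then $\langle u(z_k),v\rangle\to|I|\ne0$, a contradiction. ∎

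Fix $0<a<1/(4n)$, and put
$$\phi=\tfrac14|z|^2-a\log|f|,\qquad \lambda=\tfrac12(x\,dy-y\,dx)-a\,d\arg f,\qquad Z=\nabla\phi=\tfrac12z-au .$$
Then $d\lambda$ is the standard symplectic form and $Z$ is the Liouville field. The Hamiltonian field of a function $h$ is $X_h=i\nabla h$, so $\lambda(X_h)=Zh$.

The function $\phi$ is exhausting. By Lemma 4.1, $Z\phi=\frac14|z|^2+a^2|u|^2-na$ tends to infinity with $\phi$. Let $X$ be the completion of a large sublevel set. It contains $M$ as an open subset, and $M\subset X$ is a homotopy equivalence.

This is the usual Liouville manifold of the affine variety $M$. Indeed, take two exhausting strictly plurisubharmonic functions definable in the o-minimal structure $\mathbb R_{\exp}$. The critical points of their convex combinations lie in a compact set. Otherwise curve selection would give a definable curve of such points leaving every compact set, whereas both functions eventually have positive derivative along any such curve. The resulting Liouville deformation respects conjugation when both functions do.

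Conjugation and the circle action $z\mapsto e^{is}z$ extend to $X$. The object $L_C$ is the component of the real locus of $X$ containing $C$. The circle action has a Hamiltonian $\mu$ on $X$ with $Z\mu=\mu$, and $\mu=\frac12|z|^2-na$ on $M$.

For weights we use the principal $\mathbb Z^n$-covering with fibres
$$\{\vartheta\in\mathbb R^n:\ \ell_j(z)\in e^{i\pi\vartheta_j}\mathbb R\text{ for all }j\},$$
extended from $M$ to $X$. We give $L_C$ the section $\vartheta=0$. We also use the coarser gradings by the *total weight* $|w|=\sum w_j$ and by $w_n$.

### 4.2. The main estimate

Define
$$\psi=\phi+\tfrac14\operatorname{Re}Q=\tfrac12|x|^2-a\log|f|,\qquad G=x\cdot y-a\arg f,\qquad F_R=M\cap Q^{-1}(-R).$$
The function $G$ is multivalued, but $dG$ is well defined. Each set $\{\psi\le b\}$ is closed in $X$, because its intersection with $\{\mu\le b'\}$ is compact.

**Lemma 4.2.** *There is $c>0$ such that on $\{\psi\ge c\}$:*

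(a) *$Z\psi\ge\psi-c+1$;*

(b) *$dG(X_\psi)>0$;*

(c) *$\psi|_{F_R}$ has no critical point, for any $R\ge1$.*

*Proof.* Put $e=\frac12|x|^2+a^2|u|^2$. Below, $O(1)$ is uniform in $z$ and $R$. Lemma 4.1(b) gives
$$\psi\le\tfrac12|x|^2+na\log(|u|/\kappa)\le e+O(1).$$
We have $\nabla\psi=x-au$ and $\nabla G=i(\bar z-au)$. By Lemma 4.1(a),
$$Z\psi=e+O(1),\qquad dG(X_\psi)=e+\tfrac12|x|^2+O(1),\qquad|\nabla\psi|^2=e+\tfrac12|x|^2+O(1).$$
This proves (a) and (b).

On $F_R$ we have $x\cdot y=0$ and $|z|^2=2|x|^2+R\ge2(|x|^2+na)$. At a critical point of $\psi|_{F_R}$, the gradient $\nabla\psi$ lies in the normal line $\mathbb C\bar z$. So for some real $\alpha$,
$$|\nabla\psi|\,|z|=\langle x-au,e^{i\alpha}\bar z\rangle\le|x|^2+na .$$
Hence $|\nabla\psi|^2\le\frac12(|x|^2+na)$. Thus $e$, and therefore $\psi$, is bounded above at these points. ∎

### 4.3. The stop

Let
$$Y=\{\psi=c\},\qquad \Sigma_R=M\cap\{\operatorname{Re}Q=-R\}\quad(R\ge1).$$
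We have $Z\psi\ge1$ on $\{\psi\ge c\}$. Also $|Z\operatorname{Re}Q-\operatorname{Re}Q|\le2na<\frac12$ by Lemma 4.1(a). So the core lies in $\{\psi<c,\ \operatorname{Re}Q>-1\}$, and a trajectory crosses each of $Y$ and $\Sigma_R$ at most once, transversely. We regard these hypersurfaces as open subsets of $\partial_\infty X$, with the contact forms induced by $\lambda$.

The sets $N_R=\Sigma_R\cap\{\psi\le c\}$ are compact. They decrease with $R$, because a trajectory cannot return to $\{\psi\le c\}$. Moreover,
$$\bigcap_RN_R=\partial_\infty X\setminus Y.\tag{4}$$
Indeed, a trajectory that crosses $Y$ misses $N_R$ for large $R$. Along a trajectory outside the core that never crosses $Y$, we have $\psi<c$ and $\phi\to\infty$, so $\operatorname{Re}Q\to-\infty$.

The Hamiltonian flow of $-\operatorname{Re}Q$ is $\dot x=-2y$, $\dot y=-2x$. It preserves $M$, and along it $\frac{d}{ds}\operatorname{Im}Q=-4|z|^2$. So each orbit in $\Sigma_R$ meets $F_R$ exactly once. The Reeb field is this Hamiltonian field divided by a function with values in $[R-2na,R+2na]$. Using Reeb time $t$, we get
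$$(\Sigma_R,\lambda)\cong(F_R\times\mathbb R,\ \lambda|_{F_R}+dt).$$

The Liouville field $Z_R$ of $F_R$ is the gradient of $\psi|_{F_R}$. By Lemma 4.2(c), its core $\mathfrak f_R$ lies in the Stein domain $F_R^0=F_R\cap\{\psi\le c\}\subset N_R$. As usual for a potential, we define
$$\mathcal W(M,Q)=\mathcal W(X,\mathfrak f_1).$$

The contact vector field $V_R=-t\partial_t-Z_R$ has Hamiltonian $-t$. Its largest compact invariant set is $\mathfrak f_R$, and it attracts every compact subset of $\Sigma_R$ to $\mathfrak f_R$. It points strictly into each *box* $\{\psi|_{F_R}\le c'\}\times[-t',t']$, where $c'\ge c$ and $t'>0$.

Fix a box $B\subset\Sigma_1$ containing $N_1$ in its interior. The chambers avoid $\Sigma_1$, since $Q>0$ on them.

**Lemma 4.3.** *For every $R\ge1$, the functor $\mathcal W(X,B)\to\mathcal W(X,\mathfrak f_R)$ is a quasi-equivalence.*

*Proof.* For $R=1$ this is Lemma 2.1. Given any $R$, choose a box $B'\subset\Sigma_R$ that is contained in $B$ and contains $F_R^0$ in its interior.

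For $R'$ near $R$ we have $F_{R'}^0\subset B'\subset\Sigma_{R'}$, and $V_{R'}$ still points strictly into $B'$. So $V_{R'}$ contracts $B'$ onto $\mathfrak f_{R'}$. By Lemma 2.1, the assertion for $R'$ holds if and only if $\mathcal W(X,B)\to\mathcal W(X,B')$ is a quasi-equivalence. Its truth is therefore locally constant in $R'$. ∎

We identify all these categories with $\mathcal W(M,Q)$. Rescaling $z$ multiplies $a$ and $R$ by the same factor, so the category does not depend on $a$ either. The equivalence of Lemma 4.3 factors as
$$\mathcal W(X,B)\to\mathcal W(X,N_R)\to\mathcal W(X,\mathfrak f_R).\tag{5}$$

## 5. The tubes

**Proposition 5.1.** *There are weighted objects $T_C$ of $\mathcal W(M,Q)$ with the following properties.*

1. *$HW^*(T_C,L_D)$ is $\mathbb Z$, in degree and weight $0$, if $C=D$, and is zero otherwise.*
2. *$\bigoplus_{C,D}HW^*(T_C,T_D)\cong\mathsf V$ as weighted rings, in degree $0$.*

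*Proof.* Fix points $p_C\in C$ and angles $\frac\pi4<\theta_0<\theta_1<\theta_2<\frac\pi2$. We choose $\epsilon>0$ small, and then $a$ small depending on $\epsilon$.

*Step 1: construction.* Let $\beta$ be smooth and nondecreasing, with $\beta(r)=1$ for $r\le\frac14$ and $\beta(r)=4r$ for $r\ge\frac13$. Let $T_C^\circ$ be the Lagrangian graph
$$y=-\epsilon\nabla\bigl(\beta(|x|)\,p_C\cdot x\bigr)=-\epsilon\Bigl(\beta\,p_C+\beta'\,\frac{p_C\cdot x}{|x|}\,x\Bigr).\tag{6}$$
Where $\ell_i(x)=0$, we have $\ell_i(y)=-\epsilon\beta\ell_i(p_C)\ne0$. So $T_C^\circ\subset M$. It is a cone for $|z|\ge\frac12$.

We make it cylindrical for $Z$. On its link in the sphere $|z|=\frac12$, we have $\lambda=-a\,d\eta$, where $\eta$ is a branch of $\arg(\pm f)$ on $T_C^\circ$. The map $z\mapsto e^{ia\eta(z)/\mu}z$ takes this link to a Legendrian for $\lambda$, because $\mu$ is constant on the sphere.

As $a\to0$, the forward $Z$-flow of this Legendrian converges smoothly to the cone on compact sets. Over a shell inside $\{\frac12<|z|<1\}$ it is therefore the graph of a small closed one-form on $T_C^\circ$. This form is exact, since $\lambda$ is exact on both Lagrangians. Cutting off a primitive gives an exact Lagrangian plane that equals $T_C^\circ$ in $|z|\le\frac12$ and is cylindrical outside the unit ball.

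Let $T_C^j$ be its rotation by $e^{i\theta_j}$. In the ball $|z|\le\frac14$, this is the affine Lagrangian
$$\operatorname{Im}(e^{-i\theta_j}z)=-\epsilon p_C .\tag{7}$$

*Step 2: intersections.* In the unit ball, $T_C^j$ is $O(\epsilon)$-close to $e^{i\theta_j}\mathbb R^d$. Outside that ball, all our Lagrangians are $Z$-invariant. So for $j>k$, the tubes $T_C^j$ and $T_D^k$ meet in a single transverse point $q^{jk}_{CD}$, of size $O(\epsilon)$. Likewise $T_C^j$ meets the real locus only at $\epsilon p_C/\sin\theta_j\in C$.

Grade the Lagrangians by rotating the standard grading of $\mathbb R^d$. Each of these points is modelled on $CF(e^{i\theta}\mathbb R^d,\mathbb R^d)$ with $0<\theta<\pi$, so it has degree $0$.

On (7), the number $C_i\ell_i(z)$ has a unique argument $\pi\vartheta_i\in(\theta_j-\pi,\theta_j)$. Extended by continuity, this is our section over $T_C^j$. The intersection with $L_C$ then has weight $0$. The $i$th weight of $q^{jk}_{CD}$ is an integer in $(-1,2)$, and it is odd exactly when $C_i\ne D_i$. So $q^{jk}_{CD}$ has weight $\operatorname{sep}(C,D)$.

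*Step 3: wrapping.* When $a=0$, the coordinate $t$ on $\{\operatorname{Re}Q=-1\}$ is constant on $e^{i\theta}\mathbb R^d$, with $\tanh2t=-\cot\theta$. This value is negative and increases with $\theta\in(\frac\pi4,\frac\pi2)$. Hence, for small $\epsilon$ and $a$,
$$\partial_\infty T_C^j\subset F_1\times I_j\subset\Sigma_1$$
for disjoint intervals $I_0<I_1<I_2<0$. The rotations between the $T_C^j$ stay in $\{t<0\}$, so they avoid the stop.

The flow of $V_1$ is positive on $\{t<0\}$, increases $t$ there, and converges to $\mathfrak f_1$. By (F2) it wraps $T_C^j$ cofinally. It never meets the boundary of a chamber, nor that of $T_D^k$ for $k<j$. So $HW=HF$ for these pairs. This proves assertion 1, and shows that $HW^*(T_C^j,T_D^k)=\mathbb Z\,q^{jk}_{CD}$.

*Step 4: products.* If $D$ is not between $C$ and $E$, then $q^{10}_{DE}\,q^{21}_{CD}=0$ by weights.

Suppose $D$ is between $C$ and $E$. Use the standard complex structure on a large sublevel set of $\phi$, extended to be cylindrical at infinity. The integrated maximum principle [AS, Lemma 7.2] confines all triangles to that sublevel set. So they are ordinary holomorphic maps to $\mathbb C^d$.

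By Stokes' theorem, and since the tubes are simply connected, such a triangle has the same symplectic area as the straight triangle with the same vertices. This area is $O(\epsilon^2)$. Around each point of the sphere $|z|=\frac18$ there is a ball of fixed radius that meets at most one of the three Lagrangians, and meets it in an affine subspace. By monotonicity, for small $\epsilon$ no triangle reaches this sphere.

So we are counting triangles with the affine boundary conditions (7). This is an inhomogeneous linear problem. Its linear part is a sum of $d$ rank-one Cauchy–Riemann operators of index zero on a disc, and hence is invertible. There is exactly one solution in $\mathbb C^d$. It is regular and has size $O(\epsilon)$.

The weights at its corners add, so each $\ell_i$ has winding number zero along its boundary. By the argument principle the solution lies in $M$. Thus $q^{10}_{DE}\,q^{21}_{CD}=\pm q^{20}_{CE}$.

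Identify orientation lines by translation. The linear operator does not depend on $C,D,E$, so neither does the sign. Changing the signs of all the $q^{20}$ if necessary, we may take it to be $+$.

Each $q^{jk}_{CC}$ is invertible, since an integer multiple of it is the isomorphism given by rotation. Use these elements to identify $T_C^2,T_C^1,T_C^0$ with one object $T_C$. The product formula shows that these identifications are consistent, and that they identify $q^{21}_{CD}$, $q^{20}_{CD}$ and $q^{10}_{CD}$. Sending this common class to $v_{DC}$ proves assertion 2. ∎

## 6. Positivity and generation

**Proposition 6.1.** *Grade $\mathcal W(M,Q)$ by total weight. Then $\operatorname{Hom}^*(L_C,L_D\langle m\rangle)=0$ for $m<0$. For $m=0$, this group is $\mathbb Z\cdot\mathrm{id}$ if $C=D$ and zero otherwise.*

*Proof.* By (4), (5) and (F1), these groups inject into the corresponding groups for the stop $\partial_\infty X\setminus Y$.

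The Reeb field of $Y$ is $X_\psi/Z\psi$, where $Z\psi\ge1$. Since $X_\psi|z|^2=2x\cdot y$, the norm $|z|$ grows at most exponentially along its flow. Closed bounded subsets of $Y$ are compact, so the flow is complete. By (F2), we may use it to wrap $L_C$.

Consider a nonconstant Reeb chord between chambers. The function $G$ increases strictly along it, by Lemma 4.2(b), and $x\cdot y$ vanishes at both ends. Hence $\int d\arg f<0$ along the chord. So it contributes only to $\operatorname{Hom}^*(L_C,L_D\langle m\rangle)$ with $m>0$.

The only other intersections come from $L_C\cap\{\psi\le c\}$ when $C=D$. This is a ball, since $\psi|_C$ is strictly convex and proper. The usual Morse perturbation leaves one generator there, of weight $0$.

It follows that the groups with $m\le0$ vanish, except that $\operatorname{Hom}^*(L_C,L_C)$ is torsion-free of rank at most one. This ring acts unitally on $HW^*(T_C,L_C)=\mathbb Z$, so it equals $\mathbb Z\cdot\mathrm{id}$. ∎

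**Proposition 6.2.** *The chambers generate $\mathcal W(M,Q)$ and $\mathcal W(M)$. For each of our weight gradings, their weight shifts generate the weighted categories.*

*Proof. Step 1: the relative core near the real locus.* The function $\phi|_C$ is strictly convex and proper. Let $o_C$ be its minimum. Change $\lambda$ by the differential of the compactly supported function
$$\sum_C\chi_0(|z-o_C|)\,(x-o_C)\cdot y ,$$
where $\chi_0\ge0$ has small support and equals $1$ near $0$. This changes neither the Fukaya categories nor the structure at infinity. Let $Z'$ be the new Liouville field.

Let $H_C\ge0$ be the Hessian of $-a\log|f|$ along $C$ at $o_C$. The linearization of $Z'$ at $o_C$ is $\frac32+H_C$ in the real directions and $-\frac12-H_C$ in the imaginary directions. On $C$, the field $Z'=\nabla\phi+\chi_0\,(x-o_C)$ is tangent to $C$ and increases $\phi$ away from $o_C$. So $o_C$ is a hyperbolic zero whose unstable manifold is $L_C$.

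Let $\mathfrak c_R$ be the relative core of $(X,N_R)$ for $Z'$. It is closed and invariant, and it meets $L_C$ only at $o_C$.

Near $o_C$, the set $\mathfrak c_1$ coincides with the local stable manifold. Otherwise, take points of $\mathfrak c_1$ off that manifold tending to $o_C$. The points where their trajectories leave a small ball would accumulate at a point of $\mathfrak c_1\cap(L_C\setminus\{o_C\})$, which is empty.

So there is an open neighbourhood $O$ of the points $o_C$ such that, for every $R$, the set $\mathfrak c_R\cap O$ is a union of Lagrangian discs $\mathfrak d_C$ transverse to the $L_C$.

Put $\mathfrak c_\infty=\bigcap_R\mathfrak c_R$. By (4), it lies in $\{\psi\le c\}$. The set $\{\psi\le c,\ |y|\le1\}$ is compact, since $\phi\le c+\frac14$ on it. The closed set $\mathfrak c_\infty\setminus O$ has no real points. Hence, for some $\delta>0$,
$$|y|\ge\delta\quad\text{on }\mathfrak c_\infty\setminus O.\tag{8}$$

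*Step 2: displacement.* Let $K$ be an object of $\mathcal W(X,B)$. Then $\partial_\infty K$ is a compact subset of $Y$. Beyond $Y$ we have $Z\psi\ge\psi-c+1$ and $Z|z|^2\le|z|^2$. Also $|z|$ is bounded on the part of $M$ lying in any compact subset of $X$. So for some constant $b_K$,
$$|z|^2\le b_K\bigl(1+\max(\psi,0)\bigr)\quad\text{on }K\cap M.\tag{9}$$

The Hamiltonian flow of $x\cdot y$ is $A_s(x+iy)=e^{-s}x+ie^sy$. It preserves $M$, and $\psi\circ A_s\le\psi+nas$ for $s\ge0$. By (8), on $A_s(\mathfrak c_\infty\setminus O)$ we have
$$|z|\ge e^s\delta,\qquad \psi\le c+nas .$$
By (9), this set misses $K$ for some large $s$, which we now fix.

Let $\chi$ equal $1$ on $(-\infty,c+nas+1]$ and vanish near $+\infty$. Extend $h=\chi(\psi)\,x\cdot y$ by zero to $X$. Its flow $\varphi_h$ is complete. Indeed, on its support and for large $|z|$ we have $|x|^2=O(\log|z|)$, and so
$$|X_h\mu|=\bigl|\chi\,(|x|^2-|y|^2)-\chi'\,(x\cdot y)^2\bigr|=O(|z|^2\log|z|).$$

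By (9), $K\cap\operatorname{supp}h$ is compact. So $K'=\varphi_h^{-s}K$ is obtained from $K$ by a compactly supported exact isotopy. On $\mathfrak c_\infty$ we have $\varphi_h^s=A_s$. Therefore $K'\cap\mathfrak c_\infty\subset O$.

The sets $K'\cap\mathfrak c_R$ are compact and decreasing, so $K'\cap\mathfrak c_R\subset O$ for large $R$. By Lemma 2.2, $K$ is a twisted complex of chambers in $\mathcal W(X,N_R)$. By (5), the same holds in $\mathcal W(M,Q)$.

*Step 3: removing the stop.* It remains to isotope an arbitrary compact Legendrian off $B$. Add to $\psi|_{F_1}$ the real part of a small generic polynomial, making it Morse on the compact domain in question. This changes $\lambda|_{F_1}$ by an exact form, which we absorb into the coordinate $t$.

The resulting small perturbation of $V_1$ contracts $B$ onto a finite union of isotropic stable manifolds. Extend it to a contact vector field on $\partial_\infty X$, with flow $g_t$. A generic Legendrian misses that union, and hence misses $g_tB$ for large $t$. Then $g_t^{-1}$ takes it off $B$. ∎

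## 7. Proof of Theorem A

By Proposition 5.1, the endomorphism algebra of $T=\bigoplus_CT_C$ has cohomology $\mathsf V$, concentrated in degree $0$. It is therefore quasi-isomorphic to $\mathsf V$, compatibly with weights. We get a weight-preserving functor
$$\Phi=\hom(T,-):\operatorname{Tw}\mathcal W(M,Q)\to D(\mathsf V),\qquad\Phi(T_C)=P_C,\quad\Phi(L_C)=S_C .$$
By the Yoneda lemma, $\Phi$ is an isomorphism on morphisms out of each $T_C$.

Use the total weight. Let $\mathcal T_m$ be the triangulated subcategory generated by the objects $L_D\langle m\rangle$. Proposition 6.1 has two consequences:

- $\operatorname{Hom}^*(\mathcal T_m,\mathcal T_{m'})=0$ for $m>m'$;
- $\Phi$ is fully faithful on $\mathcal T_m$, and its values there are concentrated in weight $m$.

By Proposition 6.2, the $\mathcal T_m$ form a semiorthogonal decomposition. So each weighted object $K$ has a finite filtration with factors $K_m\in\mathcal T_m$, in which larger $m$ occur as subobjects. The complex $\Phi(K_m)$ is the weight-$m$ part of $\Phi(K)$.

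The module $P_C$ has no negative weights, and its weight-zero part is $S_C$. Taking $K=T_C$ therefore gives an exact triangle
$$R_C\to T_C\to L_C\to,\qquad R_C\in\langle\mathcal T_m:m\ge1\rangle .\tag{10}$$

We claim that
$$\Phi:\operatorname{Hom}^*(L_C\langle m\rangle,L_D)\to\operatorname{Ext}^*(S_C\langle m\rangle,S_D)$$
is an isomorphism for all $C,D,m$. For $m>0$ both sides vanish. Suppose the claim holds for all larger values of $m$. Then $\Phi$ is an isomorphism on morphisms from $R_C\langle m\rangle$ to $L_D$, and also on those from $T_C\langle m\rangle$ to $L_D$. The claim for $m$ follows from (10) and the five lemma.

Summing over weights, $\Phi$ is fully faithful on the chambers. These generate the source, and the $S_C$ generate $D^b(\mathsf V)$. So $\Phi$ is a quasi-equivalence onto $D^b(\mathsf V)$. The same conclusion holds for each of our weight gradings.

Finally, (1) is the dual of the normalized bar complex of $\mathsf V$ over $\bigoplus_C\mathbb Zv_{CC}$. It computes the derived endomorphism algebra of $\bigoplus_CS_C$. ∎

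## 8. Proof of Theorem B

**Lemma 8.1.** *In $\mathcal W(M)$, the ring $HW^*(L_C,L_C;\mathbb F_p)$ is nonzero for every prime $p$.*

*Proof.* Choose a complete flag of faces $0=\sigma_0<\sigma_1<\dots<\sigma_d=C$. Choose orthonormal coordinates such that $\sigma_j$ spans the first $j$ coordinate directions and $x_j>0$ on $\sigma_j$. For small $r>0$, consider the Lagrangian torus $\mathbb T=\{|z_j|=r^j\}$.

On $\mathbb T$, each $\ell_i$ is dominated by its first nonzero term. Each variable $z_j$ is the dominant one for some $\ell_i$, because $I(\sigma_{j-1})\ne I(\sigma_j)$. It follows that $\mathbb T\subset M$ and that $H^1(X;\mathbb R)\to H^1(\mathbb T;\mathbb R)$ is onto. Also $\mathbb T$ meets $C$ exactly once, transversely, at $(r,r^2,\dots,r^d)$.

Choose a closed one-form on $X$, pulled back from $\partial_\infty X$ near infinity, whose class restricts to $-[\lambda|_{\mathbb T}]$. Its symplectically dual vector field is complete. The time-one flow takes $\mathbb T$ to an exact torus $\mathbb T'$, which still has intersection number $\pm1$ with $L_C$.

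So the $\mathbb Z/2$-graded group $HF(\mathbb T',L_C;\mathbb F_p)$ is nonzero. It is a unital module over the ring in question. ∎

*Proof of part 1. Step 1: a cofinal sequence.* We have $\mu>0$ on $\mathfrak f_1$. Choose a circle-invariant Hamiltonian $H$ that is linear and positive at infinity, and equals $\mu$ near the circle orbit of $\mathfrak f_1$. By (F2), the objects
$$K^m=\varphi_H^{m\pi}L_C=\varphi_{H-\mu}^{m\pi}(e^{im\pi}L_C)$$
form a cofinal wrapping of $L_C$ in $\mathcal W(M)$. We perturb them slightly when transversality is needed.

The flow of $H-\mu$ fixes the stop. So in $\mathcal W(M,Q)$, the object $K^m$ is a degree shift of $L_{(-1)^mC}\langle-m\mathbf 1\rangle$.

The continuation element $c_m\in HF(K^{m+1},K^m)$ gives a morphism of weight zero in $\mathcal W(M,Q)$. By Theorem A and Proposition 3.2, it equals $k\,\Delta_{(-1)^{m+1}C}$ for an integer $k$. It becomes invertible in $\mathcal W(M)$, so $k$ is invertible in the fully wrapped ring $HW^*(L_C,L_C)$. Lemma 8.1 forces $k=\pm1$. In particular, every $\Delta_C$ becomes invertible in $\mathcal W(M)$.

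*Step 2: the limit formula.* For an object $L$ of $\mathcal W(M,Q)$, consider
$$\varinjlim_mHF(K^m,L)\to\varinjlim_mHW_{\mathfrak f_1}(K^m,L)\to HW(L_C,L).$$
The composite is an isomorphism by cofinality.

The first map is onto. To see this, represent a class in $HW_{\mathfrak f_1}(K^m,L)$ by $\alpha\in HF(K^+,L)$, for some positive isotopy $K^m\rightsquigarrow K^+$ avoiding the stop. By cofinality, for large $m'$ the isotopy $K^m\rightsquigarrow K^{m'}$ factors through $K^+$ in the full wrapping category. The image of our class at stage $m'$ is then the product of $\alpha$ with a continuation element. So it comes from $HF(K^{m'},L)$.

Both maps are therefore isomorphisms:
$$\varinjlim_mHW_{\mathfrak f_1}(K^m,L)\cong HW(L_C,L).\tag{11}$$
By exactness, (11) extends to twisted complexes $L$.

*Step 3: localization.* Let $\mathcal D$ be the thick subcategory generated by the cones of the $\Delta_C$. It maps to zero in $\operatorname{Tw}\mathcal W(M)$. So the left side of (11) vanishes for $L\in\mathcal D$, and hence inverts every morphism whose cone lies in $\mathcal D$.

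The cones of the maps $K^m\to L_C$ also lie in $\mathcal D$. By the calculus of fractions, the left side of (11) computes morphisms from $L_C$ to $L$ in the quotient by $\mathcal D$. Proposition 6.2 now shows that
$$\operatorname{Tw}\mathcal W(M,Q)/\mathcal D\to\operatorname{Tw}\mathcal W(M)$$
is fully faithful and essentially surjective. The argument respects all our weight gradings.

Formula (2) follows from (11) and Proposition 3.2. Here we use that $\operatorname{Berg}(C)=\operatorname{Berg}(-C)$ is invariant under adding $\mathbf 1$, and that $\rho(w+\mathbf 1)=\rho(w)+d$.

*Proof of part 2.* The map $z\mapsto(z/\ell_n(z),\ell_n(z))$ is an isomorphism $M\cong U\times\mathbb C^*$ of real algebraic varieties. By §4.1, it identifies $X$ with the product Liouville manifold, up to a deformation preserving the real locus. The volume form is also a product.

Grade by $w_n$. The ring $HW^*(\mathbb R_{>0},\mathbb R_{>0})$ of $\mathbb C^*$ is a Laurent polynomial ring on a generator of nonzero weight. By (F3), the functor $K\mapsto K\mathbin{\tilde\times}\mathbb R_{>0}$ is therefore fully faithful from $\mathcal W(U)$ to the weighted category of $M$.

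Its image contains the $L_C$ with $C_n=+$. Since the $\Delta_C$ are invertible, every $L_D\langle m\rangle$ is isomorphic to a degree shift of one of these. By Proposition 6.2, the functor is an equivalence on twisted complexes. The weighted form of part 1 finishes the proof. ∎

## 9. Proofs of Theorems C and D

*Proof of Theorem C.* Let $\Lambda$ be the algebra $\mathsf V$ of the coordinate arrangement in $\mathbb R^n$, for which every sign vector is a chamber. Then $\mathsf V=e\Lambda e$, where $e$ is the sum of the idempotents of our chambers.

Thus $\operatorname{mod}\mathsf V$ is the Serre quotient of $\operatorname{mod}\Lambda$ by the modules killed by $e$. The bounded derived category of a Serre quotient is the corresponding Verdier quotient [M, Theorem 3.2]. Hence
$$D^b(\mathsf V)\simeq D^b(\Lambda)/\langle S_\alpha:\alpha\text{ is not a chamber}\rangle .$$

The algebra $\Lambda$ is the $n$th tensor power of the algebra for $n=1$. For $n=1$, the dg algebra (1) is the path algebra of a two-cycle, with zero differential. So the derived endomorphism algebra of $\bigoplus_\alpha S_\alpha$ is the graded tensor power of that path algebra. Multiplying the $i$th arrow at $\alpha$ by $\prod_{j<i}\alpha_j$ makes its anticommuting squares commute. Therefore $D^b(\Lambda)\simeq\operatorname{Tw}\Pi$, and Theorem A gives the first assertion.

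The dg quotient adjoins, for each non-chamber $\alpha$, a generator of degree $-1$ and weight $0$ whose differential is $\mathrm{id}_\alpha$ [D]. In multidegree $w$ in the $s_i$, it lies in degrees at most $|w|$. Its cohomology in degree $|w|$ is the ordinary quotient of $\Pi$, which is spanned by the monomials $s^w$.

Suppose the affine arrangement is simple, with hyperplanes $H_i$. Let $w\ge0$ and $w_n=0$. Then $w\in\operatorname{Berg}(C)$ exactly when the closed affine chamber $\bar C$ meets $\bigcap_{i\in\operatorname{supp}w}H_i$. In that case $\rho(w)=|w|$.

By Proposition 3.2, the $w_n=0$ part has cohomology only in the top degree of each multidegree. So it is formal, and the monomials just described form a basis of its cohomology. Put $u_i=s_i^2$. The morphisms from $C$ to $D$ are then
$$s^{\operatorname{sep}(C,D)}\cdot\mathbb Z[u_1,\dots,u_{n-1}]\Big/\Bigl(\prod_{i\in I}u_i:\ \bar C\cap\bar D\cap\bigcap_{i\in I}H_i=\emptyset\Bigr),$$
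with multiplication of monomials. For bounded feasible $C$ and $D$, this is the definition of $\tilde B(\mathcal V)$ in [LLM2, §3.3], including its grading. ∎

**Example.** Formality fails without simplicity. Take $n\ge3$ lines through the origin in $\mathbb R^2$, with consecutive chambers $C_0,\dots,C_n=-C_0$. In (1), the Massey product of the $n$ wall crossings $a_{C_jC_{j+1}}$ is
$$\pm\sum_{0<j<n}a_{C_0C_j}\,a_{C_jC_n}.$$
The chambers strictly between $C_0$ and $-C_0$ form two chains. The weight-$\mathbf 1$ part of $\operatorname{Ext}^2$ is the reduced $H^0$ of their union, and this cocycle is the indicator of one chain. So the Massey product is $\pm\Delta$. By Theorem B, this gives the higher product on the $n$-punctured sphere found in [AAEKO].

*Proof of Theorem D.* The group $W$ acts freely on $M$. It preserves $\phi$, $\psi$, $Q$, $x\cdot y$, $f^2$ and the square of the volume form. So the grading, the total weight and the constructions of §§4 and 6 descend to $X/W$. In Step 3 of Proposition 6.2 we use an invariant polynomial. The chambers have a single embedded image $L$.

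Choose $p_{gC}=gp_C$ for $g\in W$, and construct the tubes equivariantly. For fixed $j$, the tubes $T_C^j$ are pairwise disjoint. Indeed, the difference of the bracketed expressions in (6) for $C$ and $D$ has inner product at least $\beta\,|p_C-p_D|^2$ with $p_C-p_D$, and disjointness persists for small $a$. So the tubes also have a single embedded image $T$.

Holomorphic discs and wrappings lift to $X$. The proof of Proposition 5.1 therefore gives $HW^*(T,L)=\mathbb F_2$. It also gives a basis of $HW^*(T,T)$ indexed by $W$-orbits of pairs of chambers. Write $v_g$ for the orbit of $(C,gC)$, with $C$ a fixed base chamber. Then $v_gv_{g'}=v_{gg'}$ if the lengths add, and $v_gv_{g'}=0$ otherwise. This is $\mathcal N_W$, and §7 applies unchanged.

The cofinal wrappings can be chosen $W$-invariant. So $HW^*(L,L)=\bigoplus_DHW^*(L_C,L_D)$, with or without the stop. The continuation elements of §8 lift to those upstairs, and hence equal $\Delta$. The localization argument then applies unchanged. ∎

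## References

[AAEKO] M. Abouzaid, D. Auroux, A. Efimov, L. Katzarkov, D. Orlov, *Homological mirror symmetry for punctured spheres*, J. Amer. Math. Soc. 26 (2013).

[AI] Y. Asao, S. O. Ivanov, *Magnitude homology is a derived functor*, preprint (2024).

[AKW] F. Ardila, C. Klivans, L. Williams, *The positive Bergman complex of an oriented matroid*, European J. Combin. 27 (2006).

[AS] M. Abouzaid, P. Seidel, *An open string analogue of Viterbo functoriality*, Geom. Topol. 14 (2010).

[Au] D. Auroux, *Fukaya categories of symmetric products and bordered Heegaard-Floer homology*, J. Gökova Geom. Topol. 4 (2010).

[D] V. Drinfeld, *DG quotients of DG categories*, J. Algebra 272 (2004).

[EL] T. Ekholm, Y. Lekili, *Duality between Lagrangian and Legendrian invariants*, Geom. Topol. 27 (2023).

[GPS1] S. Ganatra, J. Pardon, V. Shende, *Covariantly functorial wrapped Floer theory on Liouville sectors*, Publ. Math. IHÉS 131 (2020).

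[GPS2] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024); arXiv:1809.03427.

[K] J. Koizumi, *Magnitude homology of tope graphs*, arXiv:2607.11863.

[KL] J. Koizumi, Y. Liu, *Magnitude homology of real hyperplane arrangements*, arXiv:2604.03718.

[KS] M. Kapranov, V. Schechtman, *Perverse sheaves over real hyperplane arrangements*, Ann. of Math. 183 (2016).

[L] Y. Liu, *Mod 2 magnitude cohomology ring of real hyperplane arrangements*, arXiv:2608.24869.

[LLLM] S. Lee, Y. Li, S.-Y. Liu, C. Y. Mak, *Fukaya categories of hyperplane arrangements*, arXiv:2405.05856.

[LLM1] A. Lauda, A. Licata, A. Manion, *From hypertoric geometry to bordered Floer homology via the $m=1$ amplituhedron*, arXiv:2009.03981.

[LLM2] A. Lauda, A. Licata, A. Manion, *Strands algebras and the affine highest weight property for equivariant hypertoric categories*, arXiv:2107.06480.

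[LP] Y. Lekili, A. Polishchuk, *Homological mirror symmetry for higher dimensional pairs of pants*, Compos. Math. 156 (2020).

[M] J. Miyachi, *Localization of triangulated categories and derived categories*, J. Algebra 141 (1991).

[S] M. Salvetti, *Topology of the complement of real hyperplanes in $\mathbb C^N$*, Invent. Math. 88 (1987).

[V] A. Varchenko, *Bilinear form of real configuration of hyperplanes*, Adv. Math. 97 (1993).
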